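\documentclass{article}
\usepackage{amsfonts,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Kbar}{\overline K}
\newcommand{\kbar}{\overline k}
\newcommand{\qbar}{\overline{\mathbb Q}}
\newcommand{\ql}{\overline{\mathbb Q}_\ell}
\newcommand{\zz}{\mathbb Z}
\newcommand{\pp}{\mathbb P}
\newcommand{\aff}{\mathbb A}
\newcommand{\mo}{\mathcal O}
\newcommand{\ma}{\mathcal A}
\newcommand{\mg}{\mathcal G}
\newcommand{\mk}{\mathcal K}
\newcommand{\ml}{\mathcal L}
\newcommand{\mm}{\mathcal M}
\newcommand{\my}{\mathcal Y}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}

\title{$\ell$-independence and purity of local monodromy for generic twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

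\begin{document}
\maketitle
\begin{abstract}
Let a smooth projective variety over a $p$-adic field admit a finite morphism to an abelian variety.
We prove that, for a set of finite order characters of density one, the twisted cohomology satisfies the weight-monodromy conjecture for all $\ell\neq p$, and its Frobenius-semisimplified Weil--Deligne representation is independent of $\ell$.
\end{abstract}

\section{Introduction}
Let $K$ be a finite extension of $\mathbb Q_p$ and $X$ a smooth projective variety over $K$.
Ochiai showed that the alternating sum of the traces of an element of the Weil group on the groups $H^q(X_{\Kbar},\mathbb Q_\ell)$ does not depend on $\ell\neq p$ \cite{O}.
This was extended to finite group actions by Vidal \cite{V}, to sheaves by Zheng \cite{Z}, and to families and general valuations by H.~Kato and by Lu and Zheng \cite{K}.

Traces do not see the monodromy operator $N$, so these results do not determine conductors or local $L$-factors.
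One expects, following Serre and Tate \cite{ST} and Deligne, that the Frobenius-semisimplified Weil--Deligne representation on each $H^q$ is independent of $\ell$.
One also expects that $H^q$ is monodromy-pure of weight $q$ (Definition \ref{pure}), which is the weight-monodromy conjecture.
Both statements are known in dimension $\leq2$ \cite{RZ}, \cite{Sa}.
In higher dimension, the weight-monodromy conjecture is known for special varieties, such as complete intersections in toric varieties \cite{Sc} or in abelian varieties \cite{Wr}, and hyper-K\"ahler varieties \cite{IZ}.

We prove both statements for almost all rank one twists of any smooth projective variety which is finite over an abelian variety.
Let $A$ be an abelian variety of dimension $g$ over $K$ and $f:X\to A$ a finite morphism, where $X$ is smooth of pure dimension $n\geq1$.
For $m\geq1$, let $X_m\to X$ be the pullback of the multiplication $[m]:A\to A$.
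Let $\chi:\pi_1(A_{\Kbar},0)\to\qbar^\times$ be a continuous character of finite order, and let $K_\chi$ be the fixed field of its stabilizer in $G_K=\mathrm{Gal}(\Kbar/K)$.
If $\chi^m=1$, we view $\chi$ as a character of $A[m](\Kbar)$.
The letter $\lambda$ will denote a pair of a prime $\ell\neq p$ and an embedding $\iota:\qbar\to\ql$. We put
$$
H^q(X,\chi)_\lambda=\Hom_{A[m](\Kbar)}\bigl(\iota\chi,H^q(X_{m,\Kbar},\ql)\bigr).
$$
This is a representation of $G_{K_\chi}$ and does not depend on $m$.
We call $\chi$ {\it regular} if, for every $\lambda$, the group $H^q(X,\chi)_\lambda$ vanishes for $q\neq n$ and is monodromy-pure of weight $n$ for $q=n$.
Otherwise we call $\chi$ {\it exceptional}.

\begin{thm}\label{main}
Let $f:X\to A$ be as above.
\begin{enumerate}
\item
For every $m\geq1$, at most $Cm^{2g-1}$ of the $m^{2g}$ characters with $\chi^m=1$ are exceptional. Here, for any very ample line bundle $L$ on $A$, we may take
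$$
C=2n\sum_{j=0}^n(2n+2)^j\,\bigl|c_{n-j}(T_X)\cdot c_1(f^*L)^j\bigr|.
$$
\item
If $A$ has good reduction with geometrically simple special fiber, then only finitely many characters of order prime to $p$ are exceptional.
\item
If $\chi$ is regular, there is a Weil--Deligne representation of $K_\chi$ over $\qbar$ which gives the Frobenius-semisimplification of $H^n(X,\chi)_\lambda$ for every $\lambda$.
In particular, the conductor and the local $L$- and $\varepsilon$-factors are independent of $\lambda$.
\end{enumerate}
\end{thm}

Nothing is assumed about the equations or the reduction of $X$.
In the assertion 1, the reduction of $A$ is also arbitrary, $m$ may be divisible by $p$, and one exceptional set serves for all $\ell$.
The vanishing for most $\chi$ is the known generic vanishing theorem \cite{KW}. What is new is the purity and the $\ell$-independence of $N$.
For regular $\chi$, the dimension of $H^n(X,\chi)_\lambda$ is the absolute value of the Euler characteristic of $X$, which is nonzero for example if $X$ is a subvariety of $A$ with finite stabilizer \cite{W}.
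The closest earlier result is that of Wear \cite{Wr}. It gives purity for every $\chi$, but only when $X$ is a complete intersection in $A$.

We do not prove the two conjectures in full, since the theorem says nothing about the trivial character.
That case is as hard as the general one.
Indeed, for any smooth projective $Y$ of dimension $n$, take an abelian variety $A$ of dimension $n$ and finite morphisms $Y\to\pp^n$ and $A\to\pp^n$ in general position.
Then $X=Y\times_{\pp^n}A$ is smooth and finite over $A$, and the cohomology of $Y$ is a direct summand of that of $X$.

The assertion 1 is deduced from an estimate for arbitrary smooth projective varieties with a finite group action (Theorem \ref{estimate}). Its proof has three steps.
First, we show that, for a smooth affine $U$ of dimension $n$, the map $H^n_c(U_{\Kbar})\to H^n(U_{\Kbar})$ factors through a monodromy-pure representation.
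For this we embed a bundle over $U$ as an open subscheme of a singular complete intersection, smooth the latter, and apply Scholze's theorem.
Second, we consider the nearby cycles of $X$ on a projective space and twist them by a Kummer sheaf ramified along many general hyperplanes.
The cohomology of the twist is a direct summand of the cohomology of a smooth affine variety over $K$.
This shows that the nearby cycles are monodromy-pure. It also bounds, by Chern numbers of $X$, the cohomology of their weight graded pieces outside degree zero.
Third, an isotypic component which misses this cohomology is monodromy-pure, and by Zheng's theorems this condition does not depend on $\lambda$.

The purity of nearby cycles in the second step is a case of the local weight-monodromy conjecture. Hansen and Zavyalov proved it for models which locally have \'etale coordinates on the generic fiber \cite[Section 1.4]{HZ}.
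Our models need not have them, so we give a proof of the case that we need.
Kummer twists are used in a similar way in the generic vanishing theorem of Gabber and Loeser \cite{GL}.
For related estimates of Betti numbers in the $\ell$-adic tower of an abelian variety, see \cite{RS}.

Section \ref{affine} treats affine varieties.
In Section \ref{hyperplanes} we prove an inequality for perverse sheaves on a projective space, which we apply to nearby cycles in Section \ref{nearby}.
The main theorem is proved in Section \ref{indep}.

\section{Affine varieties and complete intersections}\label{affine}
Until the end of Section \ref{nearby} we fix a prime $\ell\neq p$.
We write $\mo_K$ for the ring of integers of $K$ and $k$ for its residue field.
The cohomology of a $K$-scheme means that of its base change to $\Kbar$, with coefficients in $\ql$ unless others are indicated.

\begin{defn}\label{pure}
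Let $V$ be an $\ell$-adic representation of $G_K$ with monodromy operator $N:V\to V(-1)$.
Assume that the eigenvalues of a lift of the geometric Frobenius are Weil numbers, and let $\gr_aV$ be the graded pieces of the filtration by their weights.
We say $V$ is {\it monodromy-pure of weight $w$} if
$N^b:\gr_{w+b}V\to\gr_{w-b}V(-b)$ is an isomorphism for every $b\geq0$.
\end{defn}
This property passes to direct summands, and it is not affected by a finite extension of $K$.

\begin{thm}[{\cite[Theorem 9.6]{Sc}}]\label{Scholze}
Let $Y$ be a geometrically connected smooth proper variety over $K$ which is a set-theoretic complete intersection in a smooth projective toric variety.
Then $H^q(Y)$ is monodromy-pure of weight $q$ for every $q$.
\end{thm}

The aim of this section is the following consequence.

\begin{prop}\label{factor}
Let $U$ be a smooth affine $K$-scheme of pure dimension $n$.
Then the natural map $H^n_c(U)\to H^n(U)$ factors, $G_K$-equivariantly, through a representation which is monodromy-pure of weight $n$.
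\end{prop}

We begin with a form of the splitting principle which preserves the middle degree.

\begin{lem}\label{split}
Let $E$ be a vector bundle of rank $r$ on $U$, and let
$\pi:V=\mathrm{Isom}(\mo^r,E)/\mathbb G_m^r\to U$ be the scheme of ordered decompositions of $E$ into line bundles.
Then $V$ is smooth and affine, and Proposition \ref{factor} for $V$ implies that for $U$.
\end{lem}
\begin{proof}
We put $e=r(r-1)/2$.
The morphism $\pi$ is Zariski locally trivial, and its fiber $F=GL_r/\mathbb G_m^r$ is smooth and affine of dimension $2e$.
Further, $V$ is an iterated affine space bundle over the flag bundle of $E$, which has relative dimension $e$.
Thus $R^q\pi_*\ql=0$ for $q>2e$, and $R^{2e}\pi_*\ql\cong\ql(-e)$.
By duality, $R^q\pi_!\ql=0$ for $q<2e$, and $R^{2e}\pi_!\ql$ is lisse of rank one.

By the polar decomposition, $F(\mathbb C)$ is diffeomorphic to the tangent bundle of the flag manifold.
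The zero section has self-intersection $\pm r!\neq0$, so $H^{2e}_c(F)\to H^{2e}(F)$ is an isomorphism.
Hence the composite
$$
R^{2e}\pi_!\ql[-2e]\to R\pi_!\ql\to R\pi_*\ql\to R^{2e}\pi_*\ql[-2e]
$$
is an isomorphism, and we use it to identify both ends with $\ql(-e)[-2e]$.
Then the natural map for $U$ factors as
$$
H^n_c(U)\to H^{n+2e}_c(V)(e)\to H^{n+2e}(V)(e)\to H^n(U).
$$
Since $\dim V=n+2e$, the assertion follows.
\end{proof}

\begin{lem}\label{ci}
Let $V$ be a smooth affine $K$-scheme of pure dimension $d$.
Assume that the class of $T_V$ in $K_0(V)$ is an integral linear combination of classes of line bundles.
Then there are a product $P$ of projective spaces and sections $f_1,\ldots,f_c$ of very ample line bundles on $P$, with $c=\dim P-d$, such that $V$ is an open subscheme of their common zero scheme.
\end{lem}
\begin{proof}
We write $[T_V]=\sum_{i=0}^sa_i[L_i]$ with $L_0=\mo_V$.
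After adding a line bundle with coefficient zero, we may assume that $L_1\otimes\cdots\otimes L_s$ is trivial.
We choose a closed immersion $V\to\aff^{r_0}\subset\pp^{r_0}$ and, for $i\geq1$, morphisms $V\to\pp^{r_i}$ pulling $\mo(1)$ back to $L_i$.
We may increase the $r_i$ by composing with linear embeddings.
The normal bundle $\nu$ of $V$ in $P=\prod_{i=0}^s\pp^{r_i}$ has the class
$$
[\nu]=\sum_{i=0}^s(r_i+1-a_i)[L_i]-(s+1)[L_0].
$$
For large $r_i$ this is the class of a direct sum of copies of the $L_i$.
Since $V$ is affine, $\nu\oplus\mo^b$ is isomorphic to such a direct sum for some $b$.
Replacing $r_0$ by $r_0+b$ replaces $\nu$ by $\nu\oplus\mo^b$.
Thus we may assume that $\nu\cong\bigoplus_{j=1}^c\mm_j|_V$ for line bundles $\mm_j$ on $P$.

The scheme $V$ is closed in $P^\circ=\aff^{r_0}\times\prod_{i\geq1}\pp^{r_i}$. Let $I$ be its ideal.
The ample line bundle $\ma=\mo(1,\ldots,1)$ is trivial on $V$.
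So, for every $b\geq0$, the $j$-th summand of $I/I^2$ gives a section of $(I/I^2)\otimes\mm_j\otimes\ma^b$.
For large $b$ this lifts to a section of $I\otimes\mm_j\otimes\ma^b$, by Serre vanishing for the projective morphism $P^\circ\to\aff^{r_0}$.
After multiplication by a power of the equation of $P\setminus P^\circ$, it extends to a section $f_j$ of a very ample line bundle on $P$.
By Nakayama's lemma, the $f_j$ generate $I$ in a neighborhood of $V$.
\end{proof}

The next lemma is an elementary case of the local constancy results of Huber \cite{H} and Kisin \cite{Ki}.
We use the \'etale cohomology of adic spaces over the completion $\mathbb C_p$ of $\Kbar$.

\begin{lem}\label{disc}
Let $B$ be an open neighborhood of $0$ in $\aff^1_K$ and let $\mk\in D^b_c(B,\mathbb F_\ell)$.
Then, for every sufficiently small closed disc $\Delta$ centered at $0$, the restriction $R\Gamma(\Delta_{\mathbb C_p},\mk)\to\mk_{\bar0}$ is an isomorphism.
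\end{lem}
\begin{proof}
The assertion is clear for sheaves supported at $0$.
After d\'evissage and shrinking $B$, we may assume that $\mk$ is the extension by zero of a locally constant sheaf $\mg$ on $B\setminus\{0\}$.
We take a finite \'etale cover trivializing $\mg$, and a point above $0$ of the normalization of $B_{\mathbb C_p}$ in it.
Near this point, the cover is given by $u\mapsto u^e$ in a suitable analytic coordinate $u$.
So, if $\Delta$ is small, $\mg$ becomes constant under the map of closed discs $\theta:\Delta'\to\Delta_{\mathbb C_p}$, $u\mapsto u^e$.
A closed disc has the $\mathbb F_\ell$-cohomology of a point, and hence $R\Gamma(\Delta',\theta^*\mk)=0$.
Since $\theta$ is a $\mu_e$-torsor away from $0$ and $\mk$ vanishes at $0$, we get
$R\Gamma(\Delta_{\mathbb C_p},\mk)=R\Gamma(\mu_e,R\Gamma(\Delta',\theta^*\mk))=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{factor}]
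We may assume $n\geq1$.
Let $E$ be the normal bundle of a closed immersion of $U$ into an affine space, and let $\pi:V\to U$ be as in Lemma \ref{split}.
Then $\pi^*E=\bigoplus_iL_i$ is a sum of line bundles, $\pi^*T_U\oplus\pi^*E$ is trivial, and $T_{V/U}=\bigoplus_{i\neq j}L_i\otimes L_j^{-1}$.
So Lemma \ref{ci} applies to $V$, and it suffices to prove the proposition for $V$.
We put $d=\dim V$ and take $P$ and $f_1,\ldots,f_c$ as in that lemma.

By Bertini's theorem, there are sections $f'_1,\ldots,f'_c$ of the same line bundles which define a smooth complete intersection.
We define $\my\subset P\times\aff^1$ by the equations $(1-t)f_j+tf'_j=0$, and write $Y_t$ for its fibers.
There is an open neighborhood $B$ of $0$ such that $Y_t$ is a smooth complete intersection for all $t\in B\setminus\{0\}$.
Let $h:\mathcal V\to B$ be obtained from $\my|_B$ by removing the closed subset $Y_0\setminus V$.
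By the Jacobian criterion, $h$ is smooth of relative dimension $d$. Its fiber at $0$ is $V$.

We put $\mk_r=Rh_!(\zz/\ell^r)$.
We choose a disc $\Delta$ over $K$ as in Lemma \ref{disc} for $\mk_1$, and a point $t\in\Delta(K)$ with $t\neq0$.
As $\mk_r$ is a successive extension of copies of $\mk_1$, the same disc works for every $r$.
Restriction to $0$ and to $t$ gives $G_K$-equivariant maps
$$
H^d_c(V,\zz/\ell^r)\overset{\sim}{\longleftarrow}H^d(\Delta_{\mathbb C_p},\mk_r)\longrightarrow H^d(Y_t,\zz/\ell^r).
$$
The cup product and the trace map of $h$ define a morphism
$\mk_r\otimes^L\mk_r\to\zz/\ell^r(-d)[-2d]$.
It gives a pairing on the middle group with values in $H^0(\Delta_{\mathbb C_p},\zz/\ell^r(-d))=\zz/\ell^r(-d)$, compatible with the cup product pairings on the two outer groups.

In the limit we obtain an equivariant map $\alpha:H^d_c(V)\to H^d(Y_t)$ which preserves the pairings.
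Let $\beta:H^d(Y_t)\to H^d(V)$ be its transpose under Poincar\'e duality.
That $\alpha$ preserves the pairings means that $\beta\alpha$ is the natural map.
Finally, $Y_t$ is geometrically connected since $d\geq1$, so $H^d(Y_t)$ is monodromy-pure of weight $d$ by Theorem \ref{Scholze}.
\end{proof}

\section{General hyperplanes}\label{hyperplanes}
In this section $\pp=\pp^r$ is a projective space over an algebraically closed field of characteristic different from $\ell$, and $Q$ is a perverse $\ql$-sheaf on $\pp$ whose support has dimension $\leq n$.
It may be wildly ramified.
A statement holds for a {\it general} tuple of linear forms $h_i$, with zero sets $H_i$, if it holds on a dense open subset of the space of tuples.
We write $h^q(Q)=\dim H^q(\pp,Q)$ and denote Euler characteristics by $e$.
For general hyperplanes, we put
$$
e_j(Q)=(-1)^je(H_1\cap\cdots\cap H_j,Q),\qquad
\mu_M(Q)=\sum_{j\geq0}\binom Mje_j(Q).
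$$
These integers are additive in $Q$, and $e_j(Q)=0$ for $j>n$.

For each $M\geq2$, we fix integers $a_1,\ldots,a_M$ with sum zero, none of which is divisible by $\ell^2$.
This is possible since $\ell^2\geq4$.
Given $h_1,\ldots,h_M$, we put $W=\pp\setminus\bigcup_iH_i$.
Let $W'\to W$ be the $\mu_{\ell^2}$-torsor defined by $y^{\ell^2}=\prod_ih_i^{a_i}$, and let $\ml$ be the rank one sheaf on $W$ attached to it by a faithful character.

\begin{lem}\label{clean}
For general $h_1,\ldots,h_M$, the maps
$H^q_c(W,Q\otimes\ml)\to H^q(W,Q\otimes\ml)$ are isomorphisms.
These groups vanish for $q\neq0$ and have dimension $\mu_M(Q)$ for $q=0$.
In particular, $\mu_M(Q)\geq0$.
\end{lem}
\begin{proof}
Let $T$ be the affine space of all tuples, and let $j:\mathcal W\to\pp\times T$ be the complement of the universal hyperplanes.
Over the chart $x_0\neq0$ of $\pp$, we may replace the coefficient of $x_0$ in $h_i$ by $z_i=h_i(x)/x_0$ as a coordinate.
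Then $j$ becomes the inclusion
$$
\aff^r\times\mathbb G_m^M\times\aff^{rM}\to\aff^r\times\aff^M\times\aff^{rM},
$$
and $Q\otimes\ml$ becomes the external product of $Q$, of nontrivial Kummer sheaves in the variables $z_i$, and of a constant sheaf.
The other charts are treated in the same way.
By the K\"unneth formula, $j_!(Q\otimes\ml)\to Rj_*(Q\otimes\ml)$ is an isomorphism.
By generic base change \cite[Th\'eor\`eme 1.9]{Df}, the same holds on the fiber over a general point of $T$.
This proves the first assertion.

Since $W$ is affine, Artin's theorem gives $H^q=0$ for $q>0$ and $H^q_c=0$ for $q<0$.
The order of $\ml$ is a power of $\ell$, so $Q\otimes\ml$ and $Q|_W$ have integral models with isomorphic reductions.
Hence they have the same compactly supported Euler characteristic, which is $\mu_M(Q)$ by inclusion and exclusion.
\end{proof}

\begin{lem}\label{bound}
Let $M\geq n+3$. Then $\mu_M(Q)>0$ if $Q\neq0$, and
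$$
\sum_{q\neq0}h^q(Q)\leq\frac{2n}{M-2}\,\mu_M(Q).
$$
\end{lem}
\begin{proof}
The universal hyperplane is smooth over $\pp$.
So generic base change gives $i^!Q\cong i^*Q(-1)[-2]$ for a general hyperplane $i:H\to\pp$, and $i^*Q[-1]$ is perverse.
Choosing general hyperplanes one after another, we obtain perverse sheaves $Q_j=Q|_{H_1\cap\cdots\cap H_j}[-j]$.
We regard them as perverse sheaves on $\pp$. They satisfy $e_i(Q_j)=e_{i+j}(Q)$, and $Q_j=0$ for $j>n$.
By Lemma \ref{clean}, the integers
$$
\delta_j=\mu_2(Q_j)=e_j(Q)+2e_{j+1}(Q)+e_{j+2}(Q)
$$
are nonnegative. The identity $(1+x)^M=(1+x)^{M-2}(1+x)^2$ gives
\begin{equation}\label{polar}
\mu_M(Q)=\sum_{j=0}^n\binom{M-2}j\delta_j\geq\delta_0+(M-2)(\delta_1+\cdots+\delta_n).
\end{equation}
If $Q\neq0$ has support of dimension $d$, then $Q_d$ is a nonzero skyscraper sheaf and $\delta_d>0$.
This proves the first assertion.

We put $b_j=h^0(Q_j)$ for $j\geq0$, and $w_j=h^{-j}(Q)+h^j(Q)$ for $j\geq1$.
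Artin's theorem on the complement of $H_{j+1}$ gives the weak Lefschetz relations
$$
h^{\pm1}(Q_j)\leq b_{j+1},\qquad h^{\pm(q+1)}(Q_j)=h^{\pm q}(Q_{j+1})\quad(q\geq1).
$$
Hence $w_j\leq2b_j$ and $e_j(Q)=b_j+\sum_{q\geq1}(-1)^qw_{j+q}$. It follows that
$$
\delta_j=b_j+(2b_{j+1}-w_{j+1})+(b_{j+2}-w_{j+2})\geq b_j-b_{j+2}.
$$
Thus, for $j\geq1$, we have $b_j\leq\delta_j+\delta_{j+2}+\cdots\leq\delta_1+\cdots+\delta_n$.
Therefore $\sum_{q\neq0}h^q(Q)=\sum_{j=1}^nw_j\leq2n(\delta_1+\cdots+\delta_n)$, and we conclude by (\ref{polar}).
\end{proof}

\section{Nearby cycles}\label{nearby}
Let $X$ be a smooth $K$-scheme of pure dimension $n$ and $\varphi:X\to\pp^r_K$ a finite morphism.
We consider the nearby cycles
$$
\Psi=R\Psi(\varphi_*\ql[n])
$$
for the model $\pp^r_{\mo_K}$.
This is a perverse sheaf on $\pp^r_{\kbar}$ with an action of $G_K$ \cite[Section 4]{I}, and its support has dimension $\leq n$.

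We recall its basic properties from \cite[Sections 1.1 and 1.2]{HZ}, applied to the normalization of $\pp^r_{\mo_K}$ in $X$ (see also \cite[Appendix]{GH}).
The inertia group acts quasi-unipotently, which gives a nilpotent morphism $N:\Psi\to\Psi(-1)$.
A continuous section of $G_K\to G_k$ descends $\Psi$ to a mixed perverse sheaf on $\pp^r_k$.
Its weight filtration does not depend on the section and is stable under $G_K$. We denote the graded pieces by $\gr_a\Psi$.
We say a mixed perverse sheaf with an action of $G_K$ is {\it monodromy-pure of weight $w$} if its graded pieces satisfy the condition of Definition \ref{pure}.

We put $\mu_M(X,\varphi)=\mu_M(\varphi_*\ql[n])$, computed over $\Kbar$.
Let $\xi=c_1(\varphi^*\mo(1))$.
The inverse image of a general linear subspace of codimension $j$ is smooth, and its Euler characteristic is $\int_Xc(T_X)\xi^j(1+\xi)^{-j}$. Hence
\begin{equation}\label{chern}
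\mu_M(X,\varphi)=(-1)^n\int_Xc(T_X)(1+\xi)^{-M}.
\end{equation}

\begin{prop}\label{local}
\begin{enumerate}
\item $\Psi$ is monodromy-pure of weight $n$.
\item For every $M\geq n+3$, we have
$$
\sum_a\sum_{q\neq0}\dim H^q(\pp^r_{\kbar},\gr_a\Psi)\leq\frac{2n}{M-2}\,\mu_M(X,\varphi).
$$
\end{enumerate}
\end{prop}
\begin{proof}
We fix $M\geq n+3$.
We choose $M$ nonzero linear forms over $\kbar$ for which Lemma \ref{clean} holds for every simple constituent of $\Psi$ on $\pp^r_{\kbar}$.
It then holds for every subquotient of $\Psi$.
After an unramified extension of $K$, we may assume that the forms are defined over $k$ and that $K$ contains the $\ell^2$-th roots of unity.
Their lifts to $\mo_K$ are Zariski dense in the space of tuples over $K$.
So we can choose lifts $h_1,\ldots,h_M$ for which Lemma \ref{clean} also holds for $\varphi_*\ql[n]$ on $\pp^r_{\Kbar}$.
They define an affine open subscheme $j:W\to\pp^r_{\mo_K}$, a finite \'etale cover $W'\to W$, and a lisse sheaf $\ml$ on $W$.

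For a subquotient $Q$ of $\Psi$, we put
$$
\Phi(Q)=H^0_c(W_{\kbar},Q\otimes\ml)=H^0(W_{\kbar},Q\otimes\ml).
$$
The functor $\Phi$ is exact by Lemma \ref{clean}, and it kills no nonzero $Q$ by Lemma \ref{bound}.
By Deligne's estimates \cite[5.1.14]{BBD}, the first expression for $\Phi(\gr_a\Psi)$ has weights $\leq a$ and the second has weights $\geq a$.
Hence
\begin{equation}\label{graded}
\gr_a\Phi(\Psi)=\Phi(\gr_a\Psi).
\end{equation}

Let $\mg=(\varphi_*\ql[n])|_{W_K}\otimes\ml$.
Since $\ml$ is lisse on $W$, both $R\Psi(j_!\mg)$ and $R\Psi(Rj_*\mg)$ restrict to $\Psi\otimes\ml$ on $W_{\kbar}$.
By adjunction, we get morphisms
$$
j_!(\Psi\otimes\ml)\to R\Psi(j_!\mg)\to R\Psi(Rj_*\mg)\to Rj_*(\Psi\otimes\ml)
$$
whose composite is the natural one.
Taking $H^0$ on $\pp^r_{\kbar}$ and using proper base change, we obtain a $G_K$-equivariant factorization of the identity
\begin{equation}\label{retract}
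\Phi(\Psi)\to H^0_c(W_K,\mg)\to H^0(W_K,\mg)\to\Phi(\Psi).
\end{equation}

The middle arrow of (\ref{retract}) is a direct summand of $H^n_c(U)\to H^n(U)$ for the smooth affine scheme $U=X\times_{\pp^r_K}W'_K$.
By Proposition \ref{factor}, it factors through a monodromy-pure representation of weight $n$.
So $\Phi(\Psi)$ is a direct summand of that representation, and is itself monodromy-pure of weight $n$.
By (\ref{graded}), the functor $\Phi$ kills the kernel and the cokernel of
$N^b:\gr_{n+b}\Psi\to\gr_{n-b}\Psi(-b)$.
They are therefore zero, which proves the assertion 1.

Comparing dimensions in (\ref{retract}), we get
$\sum_a\mu_M(\gr_a\Psi)=\mu_M(\Psi)\leq\mu_M(X,\varphi)$.
The assertion 2 follows by applying Lemma \ref{bound} to each $\gr_a\Psi$.
\end{proof}

\section{$\ell$-independence}\label{indep}
We now let $\lambda=(\ell,\iota)$ vary.
A system of complexes $(F_\lambda)$ on a scheme of finite type over $K$ or $k$ is {\it compatible} if, at every closed point, the trace of every element of the Weil group on $F_\lambda$ is the image under $\iota$ of an element of $\qbar$ independent of $\lambda$.
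Zheng proved that compatibility is preserved by nearby cycles \cite[4.15]{Z} and, for mixed perverse sheaves over $k$, by taking the weight graded pieces \cite[2.7]{Z}.
The latter rests on Gabber's theorem on intermediate extensions.

\begin{lem}\label{onelambda}
Let $\my$ be a projective $\mo_K$-scheme and $(F_\lambda)$ a compatible system of perverse sheaves on $\my_K$ such that every $R\Psi F_\lambda$ is mixed and monodromy-pure of weight $n$.
Assume that, for one $\lambda$,
\begin{equation}\label{vanish}
H^q(\my_{\kbar},\gr_aR\Psi F_\lambda)=0\quad\text{for all $a$ and all $q\neq0$}.
\end{equation}
Then, for every $\lambda$, the group $H^q(\my_K,F_\lambda)$ vanishes for $q\neq0$ and is monodromy-pure of weight $n$ for $q=0$.
\end{lem}
\begin{proof}
We descend the $R\Psi F_\lambda$ to $\my_k$ by one fixed section of $G_K\to G_k$.
By Zheng's theorems, the system $(\gr_aR\Psi F_\lambda)$ is compatible, so its $L$-function is independent of $\lambda$.
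Since $\my_k$ is proper, $H^q(\my_{\kbar},\gr_aR\Psi F_\lambda)$ is pure of weight $a+q$, and its dimension can be read off from the $L$-function.
Thus (\ref{vanish}) holds for every $\lambda$.

It follows that $H^q(\my_K,F_\lambda)=H^q(\my_{\kbar},R\Psi F_\lambda)$ vanishes for $q\neq0$, and that
$\gr_aH^0(\my_K,F_\lambda)=H^0(\my_{\kbar},\gr_aR\Psi F_\lambda)$ compatibly with $N$.
The required isomorphisms are induced by those on the graded pieces of $R\Psi F_\lambda$.
\end{proof}

Let a finite group $\Gamma$ act over $K$ on a smooth projective $K$-scheme $X$ of pure dimension $n$.
For an irreducible representation $\rho$ of $\Gamma$ over $\qbar$, we put
$H^q(X,\rho)_\lambda=\Hom_\Gamma(\iota\rho,H^q(X))$.
We define regular and exceptional $\rho$ by the same conditions as in the introduction.
These notions are not affected by a finite extension of $K$.

\begin{thm}\label{estimate}
Let $X$ and $\Gamma$ be as above.
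\begin{enumerate}
\item
Let $\varphi:X\to\pp^r_K$ be a finite morphism which is equivariant for an action of $\Gamma$ on $\pp^r_K$.
Then, for every $M\geq n+3$,
$$
\sum_{\rho\ \mathrm{exceptional}}\dim\rho\leq\frac{2n}{M-2}\,\mu_M(X,\varphi).
$$
\item
If $\rho$ is regular, there is a Weil--Deligne representation of $K$ over $\qbar$ which gives the Frobenius-semisimplification of $H^n(X,\rho)_\lambda$ for every $\lambda$.
\end{enumerate}
\end{thm}
\begin{proof}
1. The inverse image in $SL_{r+1}(\Kbar)$ of the image of $\Gamma$ in $PGL_{r+1}(K)$ is finite, so it stabilizes a lattice over a finite extension of $K$.
After extending $K$ and changing coordinates, we may assume that $\Gamma$ acts on $\pp^r_{\mo_K}$.
Let $\theta:\pp^r_{\mo_K}\to\my=\pp^r_{\mo_K}/\Gamma$ be the quotient map. It is finite, and $\my$ is projective.
We put
$$
F_{\rho,\lambda}=\Hom_\Gamma(\iota\rho,\theta_*\varphi_*\ql[n]).
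$$
These perverse sheaves form a compatible system, since they come from a single sheaf of $\qbar$-vector spaces by extension of scalars and a shift.
We have $H^q(\my_K,F_{\rho,\lambda})=H^{n+q}(X,\rho)_\lambda$.

Let $\Psi$ be as in Section \ref{nearby}.
The functor $\theta_*$ commutes with nearby cycles, is exact on perverse sheaves, and preserves purity.
So $R\Psi F_{\rho,\lambda}=\Hom_\Gamma(\iota\rho,\theta_*\Psi)$ is a direct summand of $\theta_*\Psi$, and it is monodromy-pure of weight $n$ by Proposition \ref{local}.1. Further,
$$
H^q(\my_{\kbar},\gr_aR\Psi F_{\rho,\lambda})=\Hom_\Gamma\bigl(\iota\rho,H^q(\pp^r_{\kbar},\gr_a\Psi)\bigr).
$$
We now fix one $\lambda$.
By Lemma \ref{onelambda}, if $\rho$ is exceptional, then $\iota\rho$ occurs in
$\bigoplus_a\bigoplus_{q\neq0}H^q(\pp^r_{\kbar},\gr_a\Psi)$.
The assertion follows from Proposition \ref{local}.2.

2. Let $\gamma\in\Gamma$, and let $\sigma$ be an element of the Weil group $W_K$ lying over a nonnegative power of the geometric Frobenius.
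By \cite[Appendix, Theorem A.2]{K}, the sum
$t(\gamma,\sigma)=\sum_q(-1)^q\tr((\gamma,\sigma),H^q(X))$ is an integer independent of $\ell$.
Since $\rho$ is regular, we have
$$
\tr(\sigma,H^n(X,\rho)_\lambda)=\iota\Bigl(\frac{(-1)^n}{|\Gamma|}\sum_{\gamma\in\Gamma}\tr\rho(\gamma^{-1})\,t(\gamma,\sigma)\Bigr).
$$
Applying this to the powers of $\sigma$, we see that the characteristic polynomials of $\sigma$, and hence of $\sigma^{-1}$, are independent of $\lambda$.
So the semisimplifications of the $W_K$-representations $H^n(X,\rho)_\lambda$ come from one representation $R$ over $\qbar$.

A Frobenius-semisimple Weil--Deligne representation which is monodromy-pure of weight $n$ is determined by its underlying representation of $W_K$ (cf.\ \cite[Lemma 1.4]{TY}).
Indeed, let $R_a$ be the part of $R$ of weight $a$.
Purity gives $R_{n+b}\cong R_{n+b+2}(1)\oplus S_b$ for $b\geq0$, which determines $S_b$ over $\qbar$ up to isomorphism.
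By the primitive decomposition, the Weil--Deligne representation is the sum of the strings $S_b\oplus S_b(1)\oplus\cdots\oplus S_b(b)$, where $N$ maps each term isomorphically to the next and kills the last.
This proves the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
1. After extending $K$, we may assume that $\Gamma=A[m]$ is constant.
Let $p_m:X_m\to X$ and $f_m:X_m\to A$ be the projections, so that $[m]\circ f_m=f\circ p_m$.
By the theorem of the square, the isomorphism class of $L^m$ is invariant under translation by $A[m]$.
Hence $\Gamma$ acts on the projective space $\pp^r_K$ of this complete linear system, and the embedding $A\to\pp^r_K$ is equivariant.
Its composite $\varphi:X_m\to\pp^r_K$ with $f_m$ is finite and equivariant.

Since $[m]^*L$ is numerically equivalent to $L^{m^2}$, the class $c_1(\varphi^*\mo(1))$ is numerically $m^{-1}p_m^*c_1(f^*L)$.
The morphism $p_m$ is \'etale of degree $m^{2g}$. So (\ref{chern}) gives
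$$
\mu_M(X_m,\varphi)=m^{2g}\sum_{j=0}^n(-1)^{n+j}\binom{M+j-1}jm^{-j}\,c_{n-j}(T_X)\cdot c_1(f^*L)^j.
$$
We take $M=m+n+2$.
Then $\binom{M+j-1}j\leq(m+2n+1)^j\leq(2n+2)^jm^j$ for $j\leq n$, and $M-2\geq m$.
Thus Theorem \ref{estimate}.1, applied to $X_m$, bounds the number of exceptional characters of $\Gamma$ by $Cm^{2g-1}$.

2. Let $\ma$ be the abelian scheme over $\mo_K$ extending $A$, and let $\Psi_\lambda$ be the nearby cycles of $f_*\ql[n]$ on $\ma$.
Since $\ma$ admits a closed immersion into some $\pp^r_{\mo_K}$, every $\Psi_\lambda$ is monodromy-pure of weight $n$ by Proposition \ref{local}.1.
Let $\chi$ have order $m$ prime to $p$.
Then $K_\chi/K$ is unramified and $[m]:\ma\to\ma$ is finite \'etale.
The $\iota\chi$-part $\ml_\chi$ of $[m]_*\ql$ is a lisse sheaf of rank one on $\ma_{\mo_{K_\chi}}$.
The compatible system $F_\lambda=f_*\ql[n]\otimes\ml_\chi$ satisfies
$$
H^q(A,F_\lambda)=H^{n+q}(X,\chi)_\lambda,\qquad R\Psi F_\lambda=\Psi_\lambda\otimes\ml_\chi.
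$$
In particular, $R\Psi F_\lambda$ is monodromy-pure of weight $n$.

We use Weissauer's vanishing theorem \cite[Introduction]{W}: for a perverse sheaf on a geometrically simple abelian variety over a finite field, all but finitely many of its twists by characters of the geometric fundamental group have cohomology only in degree zero.
We apply it to $\bigoplus_a\gr_a\Psi_\lambda$ for one $\lambda$.
Distinct $\chi$ of order prime to $p$ give distinct characters of $\pi_1(\ma_{\kbar})$.
So (\ref{vanish}) holds for all but finitely many of them, and these are regular by Lemma \ref{onelambda}.

3. Let $\chi^m=1$. The quotient $X_\chi=X_m/\ker\chi$ is defined over $K_\chi$, and the group $A[m]/\ker\chi$ acting on it is constant over $K_\chi$.
The $\iota\chi$-part of $H^q(X_\chi)$ is $H^q(X,\chi)_\lambda$.
Thus the assertion follows from Theorem \ref{estimate}.2 applied to $X_\chi$.
\end{proof}

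\begin{thebibliography}{BBD}
\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, {\it Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[D]{Df} P.~Deligne, {\it Th\'eor\`emes de finitude en cohomologie $\ell$-adique}, in SGA $4\frac12$, Lecture Notes in Math. 569 (1977).
\bibitem[GL]{GL} O.~Gabber and F.~Loeser, {\it Faisceaux pervers $\ell$-adiques sur un tore}, Duke Math. J. 83 (1996).
\bibitem[GH]{GH} U.~G\"ortz and T.~Haines, {\it The Jordan--H\"older series for nearby cycles on some Shimura varieties and affine flag varieties}, J. Reine Angew. Math. 609 (2007).
\bibitem[HZ]{HZ} D.~Hansen and B.~Zavyalov, {\it Arithmetic properties of $\ell$-adic \'etale cohomology and nearby cycles of rigid analytic spaces}, arXiv:2301.01800.
\bibitem[H]{H} R.~Huber, {\it A finiteness result for direct image sheaves on the \'etale site of rigid analytic varieties}, J. Algebraic Geom. 7 (1998).
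\bibitem[I]{I} L.~Illusie, {\it Autour du th\'eor\`eme de monodromie locale}, Ast\'erisque 223 (1994).
\bibitem[IZ]{IZ} K.~Ito and H.~Zou, {\it Semisimplicity, purity and Mumford--Tate conjecture for hyper-K\"ahler varieties}, arXiv:2610.07890.
\bibitem[K]{K} H.~Kato, {\it $\ell$-independence of the trace of local monodromy in a relative case}, with an appendix by Q.~Lu and W.~Zheng, arXiv:1904.02324.
\bibitem[Ki]{Ki} M.~Kisin, {\it Local constancy in $p$-adic families of Galois representations}, Math. Z. 230 (1999).
\bibitem[KW]{KW} T.~Kr\"amer and R.~Weissauer, {\it Vanishing theorems for constructible sheaves on abelian varieties}, J. Algebraic Geom. 24 (2015).
\bibitem[O]{O} T.~Ochiai, {\it $\ell$-independence of the trace of monodromy}, Math. Ann. 315 (1999).
\bibitem[RZ]{RZ} M.~Rapoport and T.~Zink, {\it \"Uber die lokale Zetafunktion von Shimuravariet\"aten. Monodromiefiltration und verschwindende Zyklen in ungleicher Charakteristik}, Invent. Math. 68 (1982).
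\bibitem[RS]{RS} A.~Roy Choudhury and K.~V.~Shuddhodan, {\it Artin vanishing along the $\ell$-adic tower of an abelian variety}, arXiv:2609.35404.
\bibitem[Sa]{Sa} T.~Saito, {\it Weight spectral sequences and independence of $\ell$}, J. Inst. Math. Jussieu 2 (2003).
\bibitem[Sc]{Sc} P.~Scholze, {\it Perfectoid spaces}, Publ. Math. IH\'ES 116 (2012).
\bibitem[ST]{ST} J.-P.~Serre and J.~Tate, {\it Good reduction of abelian varieties}, Ann. of Math. 88 (1968).
\bibitem[TY]{TY} R.~Taylor and T.~Yoshida, {\it Compatibility of local and global Langlands correspondences}, J. Amer. Math. Soc. 20 (2007).
\bibitem[V]{V} I.~Vidal, {\it Th\'eorie de Brauer et conducteur de Swan}, J. Algebraic Geom. 13 (2004).
\bibitem[Wr]{Wr} P.~Wear, {\it Perfectoid covers of abelian varieties and the weight-monodromy conjecture}, arXiv:2303.05610.
\bibitem[W]{W} R.~Weissauer, {\it Vanishing theorems for constructible sheaves on abelian varieties over finite fields}, Math. Ann. 365 (2016), arXiv:1407.0844.
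\bibitem[Z]{Z} W.~Zheng, {\it Sur l'ind\'ependance de $l$ en cohomologie $l$-adique sur les corps locaux}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\end{thebibliography}
\end{document}
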